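\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=20mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\setlist{itemsep=2pt,topsep=4pt}
\begin{document}
\title{Approximating longest paths in graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all $\Delta$ and $\varepsilon>0$, we give a deterministic polynomial-time algorithm that finds a path with at least $L^{1-\varepsilon}$ vertices in any graph of maximum degree at most $\Delta$ that has a path with $L$ vertices.
The same guarantee holds for cycles, and for trails in graphs of arbitrary degree.
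Hence, unless $\mathrm P=\mathrm{NP}$, the inapproximability conjecture of Karger, Motwani and Ramkumar fails for graphs of bounded degree.
The proof joins dynamic programming over small edge cuts to a version, for constant connectivity, of the cycle-merging method of Segal and Verstra\"ete and of Ma and Zhao.
\end{abstract}

\section{Introduction}
The \emph{longest path problem} asks for a path with as many vertices as possible in a given undirected graph.
Karger, Motwani and Ramkumar~\cite{KMR} showed in the 1990s that it has no polynomial-time approximation with constant ratio unless $\mathrm P=\mathrm{NP}$, and none with ratio $2^{\log^{1-\varepsilon}n}$ unless $\mathrm{NP}$ has quasi-polynomial algorithms.
These bounds already hold for graphs of bounded degree, and Bazgan, Santha and Tuza~\cite{BST} extended them to cubic Hamiltonian graphs.
Karger, Motwani and Ramkumar conjectured that achieving the ratio $n^{\delta}$ is NP-hard for some $\delta>0$.
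For directed graphs, Bj\"orklund, Husfeldt and Khanna~\cite{BHK} proved that even the ratio $n^{1-\varepsilon}$ is NP-hard to achieve, and their digraphs have bounded outdegree.

The published algorithms are far from these lower bounds.
Let $L$ denote the optimum.
Colour coding~\cite{AYZ} finds a path of length $\Omega(\log L)$, and Bj\"orklund and Husfeldt~\cite{BH} obtained $\Omega((\log L/\log\log L)^2)$.
Gabow~\cite{Gabow} gave the first superpolylogarithmic guarantee, which Gabow and Nie~\cite{GN} improved to $\exp(\Omega(\sqrt{\log L}))$.

More is known when the degree is bounded.
For maximum degree three, Feder, Motwani and Subi~\cite{FMS} find a cycle of length $L^{(\log_32)/2}\approx L^{0.315}$.
In $3$-connected graphs of maximum degree $\Delta$, Chen, Gao, Yu and Zang~\cite{CGYZ} find one of length $\Omega(n^{\log_d2})$ with $d=\max\{64,4\Delta+1\}$.
Feder and Motwani~\cite{FM} obtain $L^{\Omega(1/\log\Delta)}$ without any connectivity assumption.
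All these algorithms rest on lower bounds for the circumference of $3$-connected graphs.
Such bounds cannot have an exponent close to one, since some $3$-connected cubic graphs have circumference $O(n^{\log_98})$~\cite{BS}.

We show that the exponent can nevertheless be taken arbitrarily close to one.

\begin{theorem}\label{thm:main}
For all $\Delta\ge3$ and $\varepsilon>0$, there is a deterministic polynomial-time algorithm for the following task.
The input is a graph of maximum degree at most $\Delta$, some of whose vertices are marked, and two distinct vertices $u,v$.
If some $(u,v)$-path has $L$ marked vertices, then the algorithm returns a $(u,v)$-path with at least $L^{1-\varepsilon}$ marked vertices.
\end{theorem}

Trying all pairs $u,v$ gives the same guarantee for paths with free ends.
Deleting each edge $uv$ in turn gives it for cycles.
In particular, a cycle of length $n^{1-\varepsilon}$ in a cubic Hamiltonian graph can be found in polynomial time.
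So for bounded degree the conjecture of~\cite{KMR} is false unless $\mathrm P=\mathrm{NP}$, and their lower bound $2^{\log^{1-\varepsilon}n}$ cannot be raised to a power of $n$.

We do not obtain Theorem~\ref{thm:main} for unbounded degree.
If edges rather than vertices are required to be distinct, however, no bound on the degree is needed.

\begin{theorem}\label{thm:trail}
For every $\varepsilon>0$, there is a deterministic polynomial-time algorithm that finds a trail with at least $L^{1-\varepsilon}$ edges in any graph having a trail with $L$ edges.
The same holds for closed trails.
\end{theorem}

\subsection{A general criterion for merging cycles}
Segal and Verstra\"ete~\cite{SV} used Mader's theorem to merge disjoint cycles in tough graphs.
Ma and Zhao~\cite{MZ} developed this into a procedure that loses almost nothing in each round, and deduced that connected vertex-transitive graphs have linear circumference.
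Their procedure needs the connectivity between the cycles to grow as a power of their length.
We use the following algorithmic variant, in which constant connectivity suffices and the loss is a small power of the number of cycles.

\begin{theorem}\label{thm:merge}
For all $\Delta\ge3$ and $0<\delta<1$, there is an integer $s$ with the following property.
Let $H$ be a graph of maximum degree at most $\Delta$, some of whose vertices are marked.
Let $D_1,\dots,D_N$ be disjoint cycles in $H$, each with a distinguished pair of vertices.
Suppose that any two disjoint cycles of $H$, each containing a distinguished pair, are joined by $s$ disjoint paths.
Then one can find in polynomial time a cycle that contains a distinguished pair and has at least $N^{-\delta}$ times as many marked vertices as $D_1\cup\dots\cup D_N$.
\end{theorem}

\paragraph{Notation.}
The \emph{weight} $w(H)$ of a subgraph or vertex set $H$ is its number of marked vertices.
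Disjoint always means vertex-disjoint.
A vertex set is \emph{connected} if it induces a connected subgraph.
For $A\subseteq X\subseteq V(G)$, let $\partial_XA$ be the number of edges of $G$ between $A$ and $X\setminus A$, and let $\partial A=\partial_{V(G)}A$.
All algorithms are deterministic.

\subsection{Proof outline}
The proof of Theorem~\ref{thm:merge} follows the plan of~\cite[Lemma~2.3]{MZ}.
Mader's theorem supplies many disjoint paths between the cycles.
We then either insert many cycles into short stretches of other cycles, or open them into paths and reconnect these through a few sacrificed stretches.

For Theorem~\ref{thm:main}, we run a dynamic programme over the polynomially many vertex sets with few outgoing edges.
As long as the unknown optimal solution can be divided along small cuts, we treat the pieces separately.
Otherwise it passes through a highly connected region, from which hang many small pieces that have already been solved.
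We call this configuration a \emph{cluster}.
Lemma~\ref{lem:initial} turns a cluster into disjoint cycles, to which Theorem~\ref{thm:merge} applies.
The alternative between a small cut and a highly connected region is familiar from parameterized algorithms~\cite{KT,CCHPP}, and our description of such a region is a form of tangle~\cite{RSX}.

The main difficulty is that the dynamic programme may ask for more paths through a cluster than its connectivity can accommodate.
We therefore postpone the merging.
The programme returns only a \emph{scaffold}, which is a cycle together with clusters that it visits.
Proposition~\ref{prop:absorb} then chooses, among constantly many connectivity thresholds, one at which a large share of the clusters fall into groups that are far better connected internally than to the rest of the graph.
Within each group, the merged cycle can be spliced into the scaffold.

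\paragraph{Organization.}
Section~\ref{sec:merge} contains the proof of Theorem~\ref{thm:merge}, and Section~\ref{sec:main} those of Theorems~\ref{thm:main} and~\ref{thm:trail}.
Section~\ref{sec:end} treats weighted graphs and line graphs.

\section{Proof of Theorem~\ref{thm:merge}}\label{sec:merge}
Throughout this section, let $t=2\lceil5000/\delta\rceil$, $q=t^8$ and $s=32q(\Delta+1)$.

\subsection{Paths between the cycles}
Let $\mathcal T$ be a family of disjoint vertex sets.
A \emph{$\mathcal T$-path} joins two different members of $\mathcal T$ and has no internal vertex in any member.
We use a consequence of Mader's theorem~\cite{Mader}, derived in~\cite[Lemma~2.4]{MZ}, and an algorithm of Lov\'asz~\cite{Lovasz}.

\begin{theorem}[Mader; Lov\'asz]\label{thm:mader}
If $\nu$ is the maximum number of disjoint $\mathcal T$-paths, then some set of at most $2\nu$ vertices meets every $\mathcal T$-path.
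A family of $\nu$ disjoint $\mathcal T$-paths can be found in polynomial time.
\end{theorem}

Given disjoint cycles, a \emph{connector} is a path that starts on one of them, at its \emph{tail}, ends on another, at its \emph{head}, and otherwise avoids all of them.

\begin{lemma}\label{lem:ports}
Suppose that $H$ contains $N\ge2$ disjoint cycles, any two of which are joined by $s$ disjoint paths.
In polynomial time one can choose at least $N/32$ of the cycles, called \emph{guests}, and disjoint connectors such that every guest contains exactly $q$ tails and no head, and every tail is on a guest.
\end{lemma}
\begin{proof}
For each cycle $D$, add a set $T_D$ of $32q$ new vertices, each adjacent to all of $V(D)$.
Let $\mathcal T$ consist of these sets, and let $S$ meet every $\mathcal T$-path.
We show that $|S|\ge16qN$.
Call $D$ \emph{open} if $T_D\not\subseteq S$.
If at most one cycle is open, then $|S|\ge32q(N-1)\ge16qN$.

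Otherwise, no component of $H-S$ meets two open cycles.
From an open cycle $D$ there are $s$ disjoint paths to another open cycle, and each meets $S$.
So at least $s$ vertices of $S\cap V(H)$ lie on $D$ or have a neighbour in a component of $H-S$ that meets $D$.
Each vertex is counted in this way for at most $\Delta+1$ open cycles.
Thus every cycle, open or not, accounts for at least $32q$ vertices of $S$.

Theorem~\ref{thm:mader} now gives $8qN$ disjoint $\mathcal T$-paths.
Follow such a path from its end in $T_D$ until it first meets a cycle other than $D$, and keep the part after its last previous vertex on $D$.
This yields $8qN$ disjoint connectors, with at most $32q$ tails on each cycle.
Colour the cycles red and blue so that at least a quarter of the connectors go from red to blue.
A random colouring does this on average, and the method of conditional expectations finds one.
If $g$ red cycles contain at least $q$ tails of such connectors, then $2qN\le32qg+qN$.
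These $g\ge N/32$ cycles are the guests.
\end{proof}

\subsection{Decreasing the number of cycles}
\begin{lemma}\label{lem:round}
Suppose that $H$ contains $N\ge2$ disjoint cycles of total weight $W$, each containing a distinguished pair.
In polynomial time one can find $N'$ disjoint cycles, where $1\le N'<N$, that each contain a distinguished pair and have total weight at least $(N'/N)^\delta W$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:ports}, and call the cycles containing heads \emph{hosts}.
Partition the vertex set of each host into as few subpaths as possible, called \emph{segments}, with at most $q$ heads on each.
The number of segments is at most the number of guests plus the number of hosts, so at most $N$.

We will use the following observation.
Any $m\ge4$ tails on a guest $D$ cut it into $m$ arcs, and at most two of these have a vertex of a fixed distinguished pair in their interior.
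Hence one arc can be removed so that the remaining path contains this pair and has weight at least $(1-2/m)w(D)$.

Call a guest \emph{concentrated} if at least $t^6$ of its connectors end on one segment.

\smallskip\noindent\textbf{Case 1: at least $N/64$ guests are concentrated.}
A segment serves in this way for at most $t^2$ guests.
So we can greedily match at least $N/(64t^2)$ concentrated guests to distinct segments.
For a matched pair, order $t^6$ connectors between them along the segment and divide them into $t^3$ consecutive groups of size $t^3$.
The heads of some group span a subpath with at most a fraction $t^{-3}$ of the weight of the segment.
Apply the observation to the tails of this group.
The remaining path of the guest and the two connectors at its ends can replace the subpath of the segment between the two heads.

Making all these replacements gives $N'\le(1-\xi)N$ with $\xi=1/(64t^2)$.
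The weight lost is at most $2W/t^3\le\delta\xi W$.

\smallskip\noindent\textbf{Case 2: at least $N/64$ guests are not concentrated.}
The connectors of such a guest end on more than $t^2$ segments.
Declare each segment a \emph{hub} independently with probability $1/t$.
By Chernoff's inequality, the guest has connectors to fewer than $t/2$ hubs with probability at most $e^{-t/8}<1/100$.
By Markov's inequality, some choice has the following properties:
\begin{itemize}
\item there are at most $10N/t$ hubs, of total weight at most $10W/t$;
\item at least $N/128$ guests have connectors to $t/2$ distinct hubs.
\end{itemize}
The method of conditional expectations finds such a choice.

For each of these guests, apply the observation to $t/2$ connectors ending on distinct hubs.
The remaining path and the two connectors at its ends form a \emph{link} between two distinct hubs.
Regard the links as the edges of a multigraph on the hubs.
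Deleting a suitable forest makes all degrees even and leaves $e\ge N/128-10N/t$ links.
Guests whose links are not retained stay unchanged.
On each hub, list the ends of the retained links in order as $v_1,\dots,v_{2r}$, and delete the edges and internal vertices of the subpaths from $v_{2j-1}$ to $v_{2j}$.
Adding the retained links gives disjoint cycles.

Every cycle that is new contains a link, and hence a distinguished pair.
Fix an orientation of each host.
A new cycle with only one link contains a subpath of a host between two distinct hubs, and so contains the host edge that leaves some hub.
There are at most $10N/t$ such cycles.
Therefore
\[
N'\le N-e+\frac e2+\frac{10N}t\le(1-\xi)N,\qquad\text{where }\xi=\frac1{500}.
\]
The weight lost is at most $4W/t+10W/t\le\delta\xi W$.

\smallskip
In both cases the proportion of the weight retained is at least $1-\delta\xi\ge(1-\xi)^\delta\ge(N'/N)^\delta$.
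\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:merge}]
Apply Lemma~\ref{lem:round} until one cycle remains.
The product of the factors $(N'/N)^\delta$ telescopes to $N^{-\delta}$.
\end{proof}

\section{Graphs of bounded degree}\label{sec:main}
Fix $\Delta\ge3$ and $0<\varepsilon<1$.
Let $G$ be a connected graph of maximum degree at most $\Delta$, some of whose vertices are marked.
A \emph{constant} depends only on $\Delta$ and $\varepsilon$.
Put
\[
\alpha=1-\varepsilon,\qquad\gamma=1-\varepsilon/2,\qquad\delta=\varepsilon/6,\qquad J=\lceil1/\delta\rceil,
\]
and let $s$ be given by Theorem~\ref{thm:merge}.
Define
\[
b_1=\max\{s,100\Delta\},\qquad b_{i+1}=b_i^{10}\quad(1\le i\le J),\qquad a=\Delta b_{J+1},\qquad b=a^{3a+1}+\Delta.
\]
A further constant $N_0\ge20b$ will be chosen in Subsection~\ref{sec:dp}.

A subset of a connected graph is determined, up to complementation, by the edges leaving it.
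So the sets with at most a constant number of outgoing edges can be listed in polynomial time.

\subsection{Cycles through forced edges}
Let $X\subseteq V(G)$, and let $F$ be a nonempty set of new edges on $X$, called \emph{forced}.
They may be loops, and they may be parallel to other edges.
An \emph{$F$-cycle in $X$} is a cycle of the multigraph $G[X]+F$ that contains every edge of $F$.
Trying all cyclic orders reduces the next statement to the disjoint paths problem for a fixed number of paths.

\begin{theorem}[Robertson--Seymour~\cite{RSXIII}]\label{thm:RS}
For each fixed $k$, there is a polynomial-time algorithm that, given $F$ and $Z\subseteq X$ with $|F|+|Z|\le k$, finds an $F$-cycle in $X$ containing $Z$ whenever one exists.
\end{theorem}

Let $Q$ be an $F$-cycle in $X$, and let $U\subseteq X$ meet $Q$.
An \emph{excursion} is a subpath of $Q$, possibly closed, whose ends lie in $U$ and whose interior is nonempty and avoids $U$.
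Let $F_U$ consist of the edges of $F$ inside $U$ and, for each excursion, a new edge joining its ends.
Replacing the excursions by these edges turns $Q$ into an $F_U$-cycle $Q_U$ in $U$.
Conversely, any $F_U$-cycle in $U$ can be \emph{substituted} for $Q_U$: restoring the excursions gives an $F$-cycle in $X$ that agrees with $Q$ outside $U$.
For a set $U'$ disjoint from $U$, this substitution may change $F_{U'}$, but it does not change $|F_{U'}|$ or the part of the cycle inside $U'$.

Suppose that $X$ is partitioned so that $m$ edges of $G$ join different parts.
Orient $Q$.
Each excursion starts with an edge between two parts, and no two start with the same edge.
Summing over the parts $U$ that meet $Q$, we obtain
\begin{equation}\label{eq:split}
\sum_U\bigl(\partial U+|F_U|\bigr)\le\partial X+|F|+3m.
\end{equation}

\subsection{Structure of small sets}
A \emph{core} is a pair $(X,Z)$ such that $X$ is connected, $Z\subseteq X$, $|Z|\ge10$, and every $A\subseteq X$ with $\partial_XA\le b$ contains at most $1/10$ or at least $9/10$ of $Z$.
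For $j\le b$, a set $A\subseteq X$ is \emph{$j$-small} if $\partial_XA\le j$ and $|A\cap Z|\le|Z|/10$.

Single vertices are $\Delta$-small, and the components of a $j$-small set are $j$-small.
Moreover, a set with $\partial_XA\le j$ that contains less than $9/10$ of $Z$ is $j$-small.
By induction, a union of small sets whose boundaries have total size at most $j$ is therefore $j$-small.

\begin{lemma}\label{lem:parts}
Let $(X,Z)$ be a core and $\Delta\le j\le b$.
In polynomial time one can partition $X$ into connected $j$-small sets so that every $j$-small set meets at most $3j$ of them.
\end{lemma}
\begin{proof}
Start with the partition into single vertices.
Suppose that a $j$-small set $A$ meets more than $3j$ parts.
We show how to reduce the number of parts.
Since parts are connected, at most $j$ of them meet both $A$ and $X\setminus A$, and more than $2j$ lie inside $A$.
Consider each part $Y$ of the first kind in turn.
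The inequality
\[
\partial_X(A\setminus Y)+\partial_X(Y\setminus A)\le\partial_XA+\partial_XY
\]
allows us to replace either $A$ by $A\setminus Y$, or $Y$ by $Y\setminus A$, without increasing the boundary of the set replaced.

At the end, $A$ and the parts not inside it form a partition of $X$ into $j$-small sets.
Split these sets into their components.
As $X$ is connected, $A$ has at most $j$ components.
Each component of a shrunken part $Y$ is incident with an edge of $G[Y]$ that left the original set $A$, so there are at most $j$ such components in total.
Thus more than $2j$ parts have been replaced by at most $2j$.
\end{proof}

For each core we fix the partition given by Lemma~\ref{lem:parts} with $j=b$, and from now on its members are the \emph{parts} of the core.
Two parts are adjacent if an edge joins them, and distances between parts refer to this graph.
Its maximum degree is at most $b$.

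An \emph{anchor} of a core is a pair $(u,v)$ of vertices of $X$ such that no connected $a$-small set containing $u$ contains $v$ or a vertex with a neighbour outside $X$.
Anchors will be the distinguished pairs in Theorem~\ref{thm:merge}.

\begin{lemma}\label{lem:anchor}
Let $(X,Z)$ be a core, let $H\supseteq G[X]$ be an induced subgraph of $G$, and let $S\subseteq V(H)$ satisfy $|S\cap X|\le b_{J+1}$.
Then some component $M$ of $H-S$ contains at least $9/10$ of $Z$.
The set $X\setminus M$ is $a$-small, and every connected subgraph of $H$ containing an anchor meets $M$.
\end{lemma}
\begin{proof}
Partition $X$ into the components of $G[X]-S$ and the single vertices of $S\cap X$.
Any union of these sets has boundary at most $\Delta|S\cap X|\le a$ in $X$.
If all of them were $a$-small, then adding them one at a time would show that $X$ is $a$-small, which is absurd.
So one of them contains $9/10$ of $Z$, and it lies in a component $M$ of $H-S$.
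Every edge of $G[X]$ leaving $M$ ends in $S\cap X$, so $X\setminus M$ is $a$-small.

Let a connected subgraph $T$ contain an anchor $(u,v)$.
The component of $G[V(T)\cap X]$ containing $u$ contains $v$ or a vertex with a neighbour outside $X$.
So it does not lie in a component of the $a$-small set $X\setminus M$, and hence it meets $M$.
\end{proof}

\subsection{Initial families of disjoint cycles}
An \emph{ear} of a core $(X,Z)$ consists of the following:
\begin{itemize}
\item a $b$-small set $A$;
\item a path in $G[X]$ that contains an anchor, has both ends outside $A$, and has nonempty interior contained in $A$;
\item for each end of the path, a \emph{handle}, which is a connected subset of $X\setminus A$ that contains this end and meets exactly $3b+1$ parts.
\end{itemize}
We also call the path itself the ear.
Its \emph{territory} is the union of the parts that meet $A$ or one of the handles; there are at most $10b$ such parts.
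By Lemma~\ref{lem:parts}, a handle is not contained in any $b$-small set.

A \emph{cluster of level $y$}, where $y$ is a positive integer, is a core together with at least $N_0$ ears that have pairwise disjoint territories and each have weight at least $y^\alpha$.

\begin{lemma}\label{lem:initial}
Let $(X,Z)$ be the core of a cluster with $N$ ears, and let $R$ be $b$-small.
In polynomial time one can find disjoint cycles in $G[X]-R$ that each contain an ear and together contain at least $N/(2\Delta(b+1))$ ears.
\end{lemma}
\begin{proof}
Discard the at most $3b$ ears whose territories meet $R$.
Let $N'$ ears remain, with sets $A_1,\dots,A_{N'}$.
Consider the components of $G[X]-R-\bigcup_iA_i$ that contain an end of a remaining ear.
Each contains a handle, so it is not $b$-small.
Hence all of them, except possibly one containing $9/10$ of $Z$, have boundary at least $b+1$ in $X$.
Their boundaries have total size at most $b(N'+1)$.
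So there are at most $1+b(N'+1)/(b+1)$ such components.

Regard the $N'$ ears as the edges of a multigraph on these components, with loops allowed.
Deleting a forest makes all degrees even, and the number of ears left is at least
\[
N'-1-\frac{b(N'+1)}{b+1}\ge\frac{N'}{b+1}-2\ge\frac N{2(b+1)}.
\]
Each component now contains an even number of ends of these ears.
Choose a subgraph of a spanning tree of the component whose vertices of odd degree are exactly these ends.
The chosen subgraphs and the ears form a graph with all degrees even, in which the internal vertices of the ears have degree two.

Give this graph an Eulerian orientation.
Sending flow $1/\Delta$ along every arc is a circulation in which at most one unit passes through each vertex.
Assign value one to a single internal vertex of each ear, and value zero to all other vertices.
By the integrality of flows, a circulation of maximum value with unit vertex capacities can be taken to be a family of disjoint directed cycles, and it can be computed in polynomial time.
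These cycles contain at least a fraction $1/\Delta$ of the ears.
Discard those that contain no ear.
\end{proof}

\subsection{From clusters to a long cycle}
A \emph{scaffold} for $(X,F)$ consists of an $F$-cycle $Q$ in $X$ and a possibly empty family of clusters.
Their cores $(X_\ell,Z_\ell)$ are required to have pairwise disjoint sets $X_\ell\subseteq X$ and to satisfy $Z_\ell\subseteq V(Q)$.

\begin{proposition}\label{prop:absorb}
There is a constant $c>0$, independent of $N_0$, with the following property.
Suppose that $|F|\le2$, and that a scaffold for $(X,F)$ has $P$ ears in total, each of weight at least $\lambda$.
Then an $F$-cycle in $X$ of weight at least $cP^\gamma\lambda$ can be found in polynomial time.
\end{proposition}

We may assume that $P>0$.
Let $H=G[X]$, and let $N(U)$ be the set of vertices of $H-U$ with a neighbour in $U$.
Write $M_\ell(S)$ for the component of $H-S$ containing at least $9/10$ of $Z_\ell$.
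By Lemma~\ref{lem:anchor}, it exists whenever $|S\cap X_\ell|\le b_{J+1}$.
Two clusters $\ell,\ell'$ are \emph{$i$-equivalent} if $M_\ell(S)=M_{\ell'}(S)$ for all $S$ with $|S|\le b_i$.
This can be tested in polynomial time.

We first treat one group of clusters that is much better connected internally than to the rest of $H$.

\begin{lemma}\label{lem:attach}
Let $1\le i\le J$ and $k=8\Delta b_i+2$.
Let $\mathcal C$ be a nonempty family of pairwise $(i+1)$-equivalent clusters with $P'$ ears in total.
Let $U$ satisfy $|N(U)|\le k$ and $U=M_\ell(N(U))$ for $\ell\in\mathcal C$.
Suppose that we are given an $F'$-cycle $Q'$ in $U$, with $|F'|\le k$, that contains $Z_\ell\cap U$ for all $\ell\in\mathcal C$.
Then we can find in polynomial time an $F'$-cycle in $U$ of weight at least $(P')^{1-\delta}\lambda/(8\Delta(b+1))$.
\end{lemma}
\begin{proof}
Put $r=256k^3$, and note that $4kr+s+k\le b_{i+1}$.
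Fix $\ell_0\in\mathcal C$.
For $Y\subseteq U$, let $M(Y)$ be the component of $H[U]-Y$ containing at least $9/10$ of $Z_{\ell_0}$, if there is one.
When $|Y|\le4kr+s$, it exists and equals $M_\ell(Y\cup N(U))$ for every $\ell\in\mathcal C$.
In that case it meets every connected subgraph of $H$ that contains an anchor of a cluster in $\mathcal C$.

Deleting $F'$ from $Q'$ leaves at most $k$ paths.
We grow disjoint subpaths, called \emph{stems}, inwards from the ends of these paths.
Initially each stem is a single end vertex.
A path is \emph{closed} if its stems cover its vertices.
The stems of the other paths are \emph{open}.
Let $W$ be the set of vertices on stems.
A set $R\subseteq W$ is \emph{$j$-attached} if $R\setminus S$ has a neighbour in $M(W\cup S)$ for every $S\subseteq U$ with $|S|<j$.

\begin{claim}\label{clm:stems}
We can choose the stems, and a set $S^*\subseteq U$ with $|S^*|\le2kr$, so that $W\cap M(S^*)=\emptyset$, there is an open stem, and every open stem is $r$-attached.
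\end{claim}
\begin{proof}[Proof of Claim~\ref{clm:stems}]
For each stem $R$ we maintain a set $S_R$ of at most $r$ vertices such that $R\setminus S_R$ has no neighbour in $M(W\cup S_R)$.
We also maintain that $W$ avoids $M(S^*)$, where $S^*=\bigcup_RS_R$.
Initially $S_R=R$.
The second condition ensures that $M(W\cup S)$ exists when $|S|\le r$, since it contains $M(S^*\cup S)$.

Suppose that a set $S$ with $|S|<r$ shows that an open stem $R$ is not $r$-attached.
Extend $R$ by the next vertex $x$ of its path, and replace $S_R$ by $S\cup\{x\}$.
Let $S^{**}$ be the previous value of $S^*$.
For the new $W$ and $S^*$, the component $M'=M(W\cup S^*)$ exists because it contains $M(S^{**}\cup S^*)$.
The first condition persists for all stems, as the components $M(\cdot)$ only shrink when more vertices are deleted.
It implies that no vertex of $W\setminus S^*$ has a neighbour in $M'$.
Hence $M'=M(S^*)$, which gives the second condition.

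When no extension is possible, all open stems are $r$-attached.
The cycle $Q'$ meets $M(S^*)$ in a vertex of $Z_{\ell_0}$, while $W$ does not.
So some path is not closed.
\end{proof}

We now merge the ears away from the stems.
For $\ell\in\mathcal C$, the set $X_\ell\setminus M(S^*)$ is $a$-small by Lemma~\ref{lem:anchor}.
Applying Lemma~\ref{lem:initial} to each cluster gives at most $P'$ disjoint cycles in $M(S^*)$, of total weight at least $P'\lambda/(2\Delta(b+1))$.
Each contains an anchor, which we take as its distinguished pair.
If $|S|<s$, then any two cycles containing anchors both meet $M(S^*\cup S)$.
By Menger's theorem, the hypothesis of Theorem~\ref{thm:merge} therefore holds in $H[M(S^*)]$.
We obtain a cycle $D$ that avoids $W$, contains an anchor, and satisfies
\[
w(D)\ge\frac{(P')^{1-\delta}\lambda}{2\Delta(b+1)}.
\]
It remains to find an $F'$-cycle in $U$ of weight at least $w(D)/4$.
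Call a subgraph \emph{$j$-robust} if it meets $M(S)$ for every $S\subseteq U$ with $|S|<j$.

\begin{claim}\label{clm:factor}
We can find at most $k$ disjoint $(r/2)$-robust cycles in $H[U]+F'$ that together contain $F'$ and have weight at least $w(D)/2$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{clm:factor}]
For an open stem $R$, let $R^-$ be its shortest $(r/2)$-attached initial segment, and let $R^+=R\setminus R^-$.
Then $R^-$ is $(r/2)$-robust, since $M(W\cup S)\subseteq M(S)$.
By minimality, there is a set $S_1$ with $|S_1|\le r/2$ such that $R^-\setminus S_1$ has no neighbour in $M(W\cup S_1)$.
As $R$ is $r$-attached, it follows that $R^+$ is $(r/2)$-attached.

For each open stem $R$, add to $H[U]-W$ a source adjacent to all neighbours of $R^+$ in this graph.
There are at most $2k\le r/2$ sources.
Delete fewer vertices than there are sources, and let $S$ consist of the deleted vertices of $U$.
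Some source survives.
It has a neighbour in $M(W\cup S)$, which contains $M(S^*\cup S)$ and hence meets $D$.
Menger's theorem thus gives disjoint paths, one from each $R^+$ to $D$, whose interiors avoid $W$ and $D$.

Truncate each open stem at the start of its path to $D$.
The forced edges, the closed paths, the truncated stems and the paths to $D$ form at most $k$ disjoint paths with both ends on $D$.
Each of them contains some $R^-$.
Their ends cut $D$ into an even number of arcs.
Adding the heavier of the two alternating families of arcs gives the required cycles.
\end{proof}

We finish by merging these cycles one at a time into a current cycle $C$, which will always be $(r/4)$-robust.
All the other cycles remain unchanged until they are used.
By Menger's theorem, there are $r/4$ disjoint paths in $H[U]$ from $C$ to the union of the other cycles, with interiors avoiding all the cycles.
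At least $r/(4k)=(8k)^2$ of them end on the same cycle $C'$.
Divide $(8k)^2$ such paths into $8k$ groups of $8k$ that are consecutive along $C$.
Some group spans a subpath of $C$ that has no forced edge and has weight at most $w(C)/(4k)$.

The other ends of this group cut $C'$ into $8k$ arcs.
At least two of these arcs have no forced edge and have an interior of weight at most $w(C')/(4k)$.
Removing the interior of one of these two from $C'$ leaves an $(r/4)$-robust path.
Indeed, otherwise two sets $S_1,S_2$, each of size less than $r/4$, would satisfy $V(C')\cap M(S_1\cup S_2)=\emptyset$.
Using the two paths at the ends of that arc, we merge $C$ and $C'$ into an $(r/4)$-robust cycle.
It keeps all their forced edges and loses at most a fraction $1/(4k)$ of their weight.

After at most $k$ such steps we have an $F'$-cycle of weight at least $\frac34\cdot\frac12w(D)$.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop:absorb}]
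The \emph{size} of a family of clusters is its number of ears.
Let $z_i(\ell)$ be the size of the $i$-equivalence class of $\ell$.
Since $P\ge z_1(\ell)\ge\dots\ge z_{J+1}(\ell)\ge1$, every cluster satisfies $z_{i+1}(\ell)\ge P^{-1/J}z_i(\ell)$ for some $i\le J$.
Fix an $i$ that works for clusters of total size at least $P/J$.
From each $i$-equivalence class, select a largest $(i+1)$-equivalence class.
The selected classes have total size at least $P^{1-1/J}/J$.
Among them, keep $m$ classes whose sizes differ by a factor of at most two and sum to at least $P^{1-1/J}/(J(1+\log_2P))$.
Choose a representative cluster in each.

We next separate the representatives, starting with $S_0=\emptyset$.
A representative $\ell$ is \emph{alive} if $|S_0\cap X_\ell|\le10b_i$, and \emph{dead} otherwise.
Whenever two alive representatives satisfy $M_\ell(S_0)=M_{\ell'}(S_0)$, add to $S_0$ a set of at most $b_i$ vertices showing that they are not $i$-equivalent.

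Suppose that after $\tau$ steps there are $d$ dead representatives.
The sets $X_\ell$ are disjoint, so $d\le\tau/10$.
Consider the number of distinct components $M_\ell(S_0)$ with $\ell$ alive.
Each step raises it by at least one, and each death then lowers it by at most one.
Hence $\tau-d\le m$.
So the process stops with $d\le m/9$ and $|S_0|\le2mb_i$.

The components $U=M_\ell(S_0)$ of the alive representatives are now distinct, and
\[
\sum_U|N(U)|\le\Delta|S_0|\le2\Delta mb_i.
\]
At least $m/2$ of them therefore satisfy $|N(U)|\le8\Delta b_i$.
For such a component, $U=M_{\ell'}(N(U))$ for every cluster $\ell'$ in the selected class of $\ell$, since $|N(U)|\le b_{i+1}$.
Every excursion of $Q$ from $U$ contains a vertex of $N(U)$ or a forced edge, so $|F_U|\le|N(U)|+2$.

For each of these components in turn, apply Lemma~\ref{lem:attach} to $Q_U$ and substitute the result.
The corresponding classes hold at least a quarter of the ears in the $m$ classes, and $(P')^{1-\delta}\ge P'P^{-\delta}$ for each of them.
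The final $F$-cycle therefore has weight at least
\[
\frac{P^{1-1/J-\delta}\lambda}{32\Delta(b+1)J(1+\log_2P)}\ge cP^{1-3\delta}\lambda=cP^\gamma\lambda.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:dp}
Define the \emph{credit} of a scaffold to be $w(Q)$ plus $\lceil y^\gamma\rceil$ for each ear in a cluster of level $y$.
We may assume that $\varepsilon$ is rational, so that credits can be computed exactly.

We choose the remaining constants in the following order.
First, $N_0$ is sufficiently large in terms of $b$, $c$ and $\varepsilon$.
Next, $j_0\ge6$ satisfies
\[
2^j/j^2\ge4\quad\text{and}\quad2^{j-1}/j^2\ge2^{\gamma(j+1)}\qquad\text{for all }j\ge j_0,
\]
and $\eta=2^{-j_0}$.
Then $K\ge12b$ is an integer with
\begin{equation}\label{eq:K}
3b/K\le\eta^\gamma+(1-\eta)^\gamma-1.
\end{equation}
Finally, $j_1$ and $L_0$ are sufficiently large in terms of all the earlier constants.

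A \emph{state} is a pair $(X,F)$ with $\kappa(X,F):=\partial X+|F|\le K$.
There are polynomially many states.
A state is \emph{simple} if $\partial X\le b$ and $|F|\le2$.

\begin{proposition}\label{prop:dp}
In polynomial time one can compute the following for every state $(X,F)$ that has an $F$-cycle in $X$, where $L$ is the maximum weight of such a cycle:
\begin{enumerate}[label=\textup{(\roman*)}]
\item a scaffold of credit at least $\bigl(1-\kappa(X,F)/K\bigr)L^\gamma$;
\item if the state is simple, an $F$-cycle in $X$ of weight at least $L^\alpha$.
\end{enumerate}
\end{proposition}

Theorem~\ref{thm:main} follows by passing to the component containing $u$ and $v$ and applying (ii) to the state $(V(G),\{uv\})$.

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop:dp}]
We process the states in order of increasing $|X|$.
Fix a state, let $\kappa=\kappa(X,F)$, and let $C$ be an $F$-cycle in $X$ of weight $L$.
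The algorithm does not know $C$.
It tries each construction below with all of the polynomially many possible choices, and keeps the best valid result.
So it suffices to exhibit one successful choice.

If $L\le L_0$, then Theorem~\ref{thm:RS}, applied to the marked vertices of $C$, gives both (i) and (ii).
Assume that $L>L_0$.

Two of the constructions \emph{assemble} a scaffold from a partition of $X$ into a bounded number of proper subsets, with a bounded number of edges between them.
To do so, we guess the edges of $C$ between different sets, and which of their ends are joined by $C$ within each set.
This determines $F_U$ for each set $U$ meeting $C$.
For these sets in turn, we substitute the scaffold stored for $(U,F_U)$ and update the sets $F_{U'}$.
If $(U,F_U)$ is not a state, we substitute any $F_U$-cycle given by Theorem~\ref{thm:RS}.
When $U$ is treated, the part of $C$ inside $U$ still forms an $F_U$-cycle.
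Put $L_U=w(V(C)\cap U)$ and $\kappa_U=\partial U+|F_U|$.
By induction, the result has credit at least
\begin{equation}\label{eq:assemble}
\sum_UL_U^\gamma\max\{0,\,1-\kappa_U/K\}.
\end{equation}

\smallskip\noindent\textbf{Case 1: $X$ is disconnected, or some $A\subseteq X$ with $\partial_XA\le b$ has $\eta L\le L_A\le(1-\eta)L$.}
If $X$ is disconnected, let $A$ be one of its components.
In both situations assemble from $A$ and $X\setminus A$, and write $L_A=xL$.
By~\eqref{eq:split} and~\eqref{eq:assemble}, the credit is at least
\[
L^\gamma\Bigl(x^\gamma+(1-x)^\gamma-\frac{\kappa+3\partial_XA}K\Bigr)\ge L^\gamma\Bigl(1-\frac\kappa K\Bigr).
\]
The inequality follows from $\partial_XA=0$ in the first situation, and from~\eqref{eq:K} and concavity in the second.

\smallskip
Suppose from now on that Case~1 does not apply.
Let $z=20(b+K)$, and choose a set $Z$ of $z$ marked vertices of $C$, spaced as evenly as possible among its marked vertices.
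Consider a set $A$ with $\partial_XA\le b$ and $L_A<\eta L$.
The cycle $C$ meets $A$ in at most $b+K$ paths.
Such a path with $h$ vertices of $Z$ has weight at least $(h-1)\lfloor L/z\rfloor\ge(h-1)L/(2z)$.
Hence $|A\cap Z|\le b+K+2\eta z\le z/10$.
For every set with $\partial_XA\le b$, this applies either to $A$ or to $X\setminus A$.
So $(X,Z)$ is a core, and every $b$-small set satisfies $L_A<\eta L$.

Group the parts $Y$ of this core according to the integer $j\ge j_0$ with $2^{-j-1}L\le L_Y<2^{-j}L$, ignoring those with $L_Y=0$.
Since $\sum_{j\ge j_0}j^{-2}<1$, the parts in some group $j$ have total $C$-weight at least $L/j^2$.
Let $\mathcal Y$ consist of $m=\lceil2^j/j^2\rceil$ parts from this group.

\smallskip\noindent\textbf{Case 2: $j\le j_1$.}
Assemble from the members of $\mathcal Y$ and the rest of $X$.
By~\eqref{eq:split}, we have $\sum_{Y\in\mathcal Y}\kappa_Y\le K+3bm$.
Hence the credit is at least
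\[
(2^{-j-1}L)^\gamma\Bigl(m-1-\frac{3bm}K\Bigr)\ge(2^{-j-1}L)^\gamma\,\frac m2\ge L^\gamma.
\]

\smallskip\noindent\textbf{Case 3: $j>j_1$.}
We build one cluster with core $(X,Z)$ and level $y=\lceil2^{-j-1}L/b\rceil$.
Call a vertex of $X$ \emph{exceptional} if it is an end of a forced edge or has a neighbour outside $X$.
There are at most $2K$ exceptional vertices.
At most $b^{7b+1}$ parts lie within distance $7b$ of any given part.
As $j_1$ is large, at least $m/2$ members of $\mathcal Y$ are therefore at distance more than $7b$ from every part with an exceptional vertex.
Call them \emph{good}.

\begin{claim}\label{clm:ear}
In polynomial time we can list ears of weight at least $y^\alpha$ so that, for every good part $Y$, the territory of some listed ear lies within distance $7b$ of $Y$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{clm:ear}]
Let $Y$ be good.
The cycle $C$ meets $Y$ in at most $b$ paths, and one of them has weight at least $y$.
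Extend it to a maximal subpath $T$ of $C$ that lies in a connected $b$-small set.
Let $A$ be a maximal connected $b$-small set containing $T$.
It meets at most $3b$ parts, so it lies within distance $3b$ of $Y$ and contains no exceptional vertex.
In particular, $\partial A\le b$.

Let $u,u'$ be the ends of $T$, and let $x,x'$ be the vertices that follow them on $C$ outside $T$.
The edges $ux$ and $u'x'$ are not forced.
The maximality of $T$ gives $x,x'\notin A$, and $x\ne x'$ because $C$ contains all of $Z$.
A component of $G[X]-A$ with less than $9/10$ of $Z$ would be $b$-small and could be added to $A$.
Hence $X\setminus A$ is connected.
It meets at least $m-3b>3b$ parts, so we can grow handles at $x$ and $x'$ one vertex at a time.
Any such handles lie within distance $7b$ of $Y$.

We next find an anchor on $T$.
The path $T$ lies in no $(b-\Delta)$-small set, since adding $x$ to that set and passing to a component would contradict its maximality.
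Apply Lemma~\ref{lem:parts} with parameter $a$.
In the resulting partition, every connected $a$-small set containing $u$ lies within distance $3a-1$ of the member containing $u$.
There are at most $a^{3a}$ members within this distance, and their union is $(b-\Delta)$-small because $a^{3a+1}=b-\Delta$.
Choose $v\in V(T)$ outside this union.
A connected $a$-small set containing $u$ is also $b$-small, so it lies within distance $6b$ of $Y$ and has no exceptional vertex.
Thus $(u,v)$ is an anchor.

Let $vv'$ be an edge of $T$, and let $F'$ consist of forced edges $uu'$ and $vv'$.
Then $(A,F')$ is a simple state with $|A|<|X|$, and $T$ gives it an $F'$-cycle of weight at least $y$.
By induction, the stored $F'$-cycle has weight at least $y^\alpha$.
Replace its forced edge $vv'$ by the edge $vv'$ of $G$, delete the forced edge $uu'$, and add $ux$ and $u'x'$.
The result is an ear.

The algorithm performs this last step for all choices of $A,u,u',v,v',x,x'$, grows handles whenever possible, and lists the valid ears of weight at least $y^\alpha$.
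\end{proof}

Choose from this list a maximal family of ears with pairwise disjoint territories, say $N$ of them.
By maximality, every good part lies within distance $7b$ of a chosen territory.
Each territory has at most $10b$ parts, so
\[
N\ge\frac{m/2}{10b\cdot b^{7b+1}}\ge\max\bigl\{N_0,\,(2^{j+1}b)^\gamma\bigr\},
\]
where the last inequality uses $j>j_1$ and $\gamma<1$.
These ears form a cluster.
Theorem~\ref{thm:RS} gives an $F$-cycle in $X$ containing $Z$, since $C$ is one.
The resulting scaffold has credit at least $Ny^\gamma\ge L^\gamma$.
This completes the proof of (i).

\smallskip
For (ii), we have $\kappa\le b+2\le K/2$, so the scaffold from (i) has credit at least $L^\gamma/2$.
If its cycle $Q$ has $w(Q)\ge L^\gamma/4$, then $w(Q)\ge L^\alpha$ because $L>L_0$.
Otherwise, list the levels of its ears as $y_1\ge y_2\ge\cdots$.
Then $\sum_hy_h^\gamma\ge L^\gamma/8$.

For each $h$, apply Proposition~\ref{prop:absorb} using only the clusters of level at least $y_h$.
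These have at least $\max\{h,N_0\}$ ears.
If $\omega$ is the largest weight obtained, then $\omega\ge c\max\{h,N_0\}^\gamma y_h^\alpha$ for every $h$.
Consequently,
\[
\frac{L^\gamma}8\le\Bigl(\frac\omega c\Bigr)^{\gamma/\alpha}\sum_{h=1}^\infty\max\{h,N_0\}^{-\gamma^2/\alpha}.
\]
Since $\gamma^2>\alpha$, the series converges, and its sum tends to zero as $N_0\to\infty$.
We choose $N_0$ so that the sum is at most $c^{\gamma/\alpha}/8$.
Then $\omega\ge L^\alpha$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trail}}\label{sec:trail}
Given any graph $G$, we construct a graph $G'$ of maximum degree at most three.
For each vertex $v$ and each edge $e$ at $v$, take a path $P_{v,e}$ whose vertices $x_{v,e,f}$ are indexed by the edges $f$ at $v$, starting with $x_{v,e,e}$.
For distinct edges $e,f$ at $v$, join $x_{v,e,f}$ to $x_{v,f,e}$.
For each edge $e=uv$, add a marked vertex $m_e$ adjacent to $x_{u,e,e}$ and $x_{v,e,e}$.

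The marked vertices of a path in $G'$, taken in order, give a trail in $G$.
Those of a cycle give a closed trail.
Conversely, if a trail passes through $v$ from $e$ to $f$, then we can join $m_e$ to $m_f$ through $P_{v,e}$ and $P_{v,f}$.
Different passages use different paths.
So every trail corresponds to a path in $G'$, and every closed trail to a cycle, with one marked vertex for each edge.
Now apply Theorem~\ref{thm:main} to $G'$.\qed

\section{Concluding remarks}\label{sec:end}
The bound on the degree enters in two essential places.
It makes small edge cuts the only obstacles to connectivity, so that the dynamic programme has polynomially many states.
It also converts pairwise connectivity into many simultaneous connectors in Lemma~\ref{lem:ports}.
We do not know whether Theorem~\ref{thm:main} holds, in polynomial time, for all graphs.
We have made no attempt to optimize the exponent of the running time, which grows very quickly with $\Delta$ and $1/\varepsilon$.

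We close with three further consequences, two of which concern graphs of unbounded degree.

\begin{theorem}\label{thm:more}
For every $\varepsilon>0$, each of the following problems has a polynomial-time $n^\varepsilon$-approximation:
\begin{enumerate}[label=\textup{(\roman*)}]
\item finding a heaviest cycle in a graph of bounded degree with nonnegative edge weights;
\item finding a heaviest closed trail in any graph with nonnegative edge weights;
\item finding a longest cycle in a line graph.
\end{enumerate}
\end{theorem}
\begin{proof}
Constant factors, and polynomial changes in $n$, can be absorbed by decreasing $\varepsilon$ and solving bounded instances exactly.

For (i), let $W>0$ be the optimum.
Guess the largest edge weight $\mu$ on an optimal cycle, and delete all heavier edges.
Subdivide each edge of weight $x$ by $\lfloor2nx/\mu\rfloor$ marked vertices.
The optimal cycle receives between $nW/\mu$ and $2n^2$ marked vertices.
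Theorem~\ref{thm:main} therefore gives a cycle of weight at least $(2n^2)^{-\varepsilon}W/2$.

For (ii), apply (i) to the graph $G'$ of Subsection~\ref{sec:trail}, placing the weight of $e$ on one edge at $m_e$.

For (iii), first compute a graph $R$ whose line graph is the input~\cite{Roussopoulos}.
Harary and Nash-Williams~\cite{HNW} proved, constructively, that the line graph of a graph with at least three edges is Hamiltonian exactly when some closed trail, possibly a single vertex, is incident with every edge.
So it suffices to find a closed trail of $R$ that is incident with approximately as many edges as possible.
Up to a factor of two, this number is the sum of the degrees of the vertices on the trail.
Attach a triangle of total weight $\deg_R(v)$ to each vertex $v$, give the edges of $R$ weight zero, and apply (ii).
\end{proof}

\section*{AI Declaration}
The proofs and the text of this paper were produced by an AI system.
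They have not been checked by a human referee.

\end{document}
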